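\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
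\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\HOM}{\mathbf{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Perf}{\on{Perf}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\GL}{\on{GL}}
\newcommand{\SO}{\on{SO}}
\newcommand{\Or}{\on{O}}
\newcommand{\Spin}{\on{Spin}}
\newcommand{\Cl}{\on{Cl}}
\newcommand{\tG}{\widetilde G}

\begin{document}
\title[Fourier transform and Fano schemes of quadric fibrations]{Fourier transform, higher Clifford algebras, and Fano schemes of quadric fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kuznetsov has described the derived category of a quadric fibration in terms of the even Clifford algebra. We solve the corresponding problem for the relative Fano scheme of linear subspaces of any dimension, with no restriction on the singular fibers. The result is a full semiorthogonal decomposition with explicit multiplicities. The new components come from noncommutative resolutions of the double covers of the degeneracy loci. We obtain the decomposition as the Fourier transform of one for a resolution of a variety of symmetric matrices. As an application we decompose these Fano schemes for pencils of quadrics. For lines this gives the decomposition conjectured by Shah.
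\end{abstract}
\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

In \cite{Ku1} Kuznetsov has computed the derived category of a family of quadrics. Let $S$ be a complex quasi-projective variety, $\cV$ a vector bundle of rank $N$ on $S$, and $q:\Sym^2\cV\to\cL$ a quadratic form with values in a line bundle. For $1\le r<N$ let
\[
F_r\subset\Gr(r,\cV)
\]
be the relative Fano scheme of $r$-dimensional isotropic subspaces, also called the relative orthogonal Grassmannian. For smooth $S$ and nowhere vanishing $q$, Kuznetsov shows that $D^b(F_1)$ decomposes into $N-2$ copies of $D^b(S)$ and one copy of $D^b(S,\Cl_0)$, where $\Cl_0$ is the sheaf of even Clifford algebras.

For $r>1$ the literature contains only partial answers. If $q$ is nondegenerate, the fibers are homogeneous and one can use representation theory; see \cite{KP,SvdK}. In the presence of singular fibers, Kuznetsov \cite{Ku2} has treated lines in generic families of quadric surfaces over a threefold. Shah \cite{Sh2} has embedded one copy of $D^b(S,\Cl_0)$ into $D^b(F_r)$ when $r\le N/2$ and all fibers have rank at least $2r-1$. For $r=2$ he has found a decomposition up to a residual category, which he computed for smooth fibrations. For lines in a pencil of even-dimensional quadrics he has conjectured a decomposition into exceptional objects and copies of the derived category of the associated hyperelliptic curve \cite[Conjecture 33]{Sh1}. Motivic evidence in the case of pencils was given by Ji and Suzuki \cite{JS}.

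In this paper we give a full decomposition for all $r$, $N$ and $q$. We attach to $q$ a sequence of algebras $\cC_0,\cC_1,\dots,\cC_{N-1}$ on $S$, which we call higher Clifford algebras. We have $\cC_0=\cO_S$, and $\cC_1$ is Morita equivalent to $\Cl_0$ where $q\ne0$. For $j\ge2$ let $\rho$ be the even one of the two numbers $N+1-j$, $N+2-j$. Then $\cC_j$ lives on the locus where $q$ has rank at most $\rho$. For generic $q$ it is a noncommutative resolution of the natural double cover of this locus, twisted by a Brauer class if $j$ is odd.

\begin{thm}[Theorem~\ref{thm-main}]
There is an $S$-linear semiorthogonal decomposition of $\Perf(F_r)$ consisting of $m_j$ copies of $\Perf(S,\cC_j)$ for $j=0,\dots,r$, where $m_j$ is the coefficient of $t^{r-j}$ in
\begin{equation}\label{mult}
\sum_{s=0}^{N-r-1}\binom{N-r-1}{s}\,t^s\,(1+t^2)^{\lfloor (N-r-1-s)/2\rfloor}.
\end{equation}
\end{thm}

If the equations of $F_r$ do not form a regular sequence, $F_r$ is given its derived structure. Likewise the $\cC_j$ are in general dg algebras.

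\begin{corollary}[Corollary~\ref{cor-pencil}]
For a pencil of quadrics in $\bP^{2g+1}$ with smooth base locus, $D^b(F_r)$ decomposes into $2m_0$ exceptional objects and $m_1+m_2$ copies of the derived category of the associated hyperelliptic curve.
\end{corollary}

\begin{remark}
For $r=2$ the corollary is the decomposition conjectured in \cite{Sh1}. In this case $m_0$ and $m_1$ are the numbers of copies of $D^b(S)$ and $D^b(S,\Cl_0)$ found in \cite{Sh2}, and $m_2=1$. Thus $\Perf(S,\cC_2)$ takes the place of the residual category. Our embeddings are constructed differently from those of \cite{Sh2}, and we do not compare them.
\end{remark}

The strategy is the one by which Chen, Vilonen and Xue \cite{CVX} computed the cohomology of Fano varieties of intersections of two quadrics. Let $V=\bC^N$. The universal Fano scheme $\check Z$ is a subbundle of the trivial bundle $\Gr(r,V)\times\Sym^2V^*$, and its annihilator $Z$ resolves the variety of symmetric matrices of rank at most $r$:
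\[
\begin{CD}
Z=\{(U,p)\mid p\in\Sym^2U\} @.\qquad\qquad @. \check Z=\{(U,q)\mid q|_U=0\}\\
@VVV @. @VVV\\
\Sym^2V @. @. \Sym^2V^*.
\end{CD}
\]
The Fourier transform exchanges such orthogonal families. So one decomposes the easier family $Z$ and then finds the transform of each piece. In \cite{CVX} this is done for perverse sheaves, and the pieces are provided by the decomposition theorem. We do it for coherent sheaves, where the Fourier transform is Koszul duality \cite{BGG,MR}.

We decompose $D^b(Z)$ in \S\ref{sec-dual} by the method of windows \cite{HL,BFK,DS}. The argument is close to the one used by Toda \cite{To} for the Quot formula, the analogue of our theorem for matrices without symmetry. The pieces are described by algebras of covariants of the kind studied by \v Spenko and Van den Bergh, who compared them with $D^b(Z)$ in \cite{SV2}; see also \cite{SV1}. Their Fourier transforms are computed in \S\ref{sec-ext}, which does not depend on \S\ref{sec-proof} or on the decomposition in \S\ref{sec-dual}. The answer is a form of the duality for orthogonal gauge groups predicted by Hori \cite{Hor}, whose symplectic analogue is due to Rennemo and Segal \cite{RS}. We prove the form we need with a Dirac operator. A related use of Howe duality together with Koszul duality appears in \cite{Sa}.

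\section{Higher Clifford algebras}\label{sec-alg}
In this section we define the algebras $\cC_j$ and state the main results.

\subsection{Notations}
Let $V$ be a vector space of dimension $N\ge2$. Put $G=\GL(V)$ and $W=\Sym^2V$, so that $W^*$ is the space of quadratic forms on $V$. The center of $G$ grades every $G$-module by \emph{weight}, with $V$ of weight $1$. We write $P(a,b)$ for the set of partitions with at most $a$ rows and $b$ columns, which is empty if $b<0$. The transpose of $\lambda$ is $\lambda'$, and $\Sigma^\lambda$ is the Schur functor.

All categories are idempotent complete pretriangulated dg categories, and all functors between them are derived. A category is \emph{linear} over a stack if it is a module over the perfect complexes on that stack; see \cite{Pe}. A \emph{$G$-category} is a category linear over $BG$. For two objects of a $G$-category, $\HOM(C,D)$ is the complex of rational $G$-modules defined by
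\[
\RHom_G(E,\HOM(C,D))=\RHom(E\otimes C,D).
\]
For equivariant sheaves it is $\RHom$ computed without equivariance. We say that some objects \emph{generate} a $G$-category if their tensor products with $G$-modules generate it as a thick subcategory. If $\cT$ generates and $\HOM(\cT,\cT)$ is an algebra $R$ in degree $0$, then the category is equivalent to the category $\Perf_G(R)$ of equivariant perfect $R$-modules.

Let $\tG=G\times\mathbb G_m$ act on $W^*$, the second factor scaling the values of a form. A triple $(\cV,\cL,q)$ on $S$ is the same as a morphism
\[
\phi:S\to[W^*/\tG],
\]
and $F_r$ is the derived pullback of $[\check Z/\tG]$ along $\phi$. The subgroup $\Theta=\{(t,t^2)\}\cong\mathbb G_m$ of $\tG$ acts trivially on $W^*$ and on $\check Z$, and $\tG=(G\times\Theta)/\{\pm1\}$. So to extend a $G$-equivariant structure on these spaces to $\tG$ is to give a grading whose parity is the action of $-1\in G$.

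\subsection{The spin module}
Fix $j\ge0$ and $w\ge1$. Let $K$ and $H$ be nondegenerate quadratic spaces of dimensions $j$ and $2w$. The spin module of $K\otimes H$ is $\bS=\Lambda(K\otimes\bC^w)$, and $\Or(K)\times\Spin(H)$ acts on it. Let $\Gamma(j,w)$ be the set of partitions $\lambda$ with $\lambda_1\le w$ and $\lambda_1'+\lambda_2'\le j$. We recall skew Howe duality.

\begin{fact}[\cite{How}]\label{howe}
We have $\bS=\bigoplus_{\lambda\in\Gamma(j,w)}M_\lambda\boxtimes M'_\lambda$, where $M_\lambda$ is the irreducible $\Or(K)$-module labelled by $\lambda$, and $M'_\lambda$ is the irreducible $\Spin(H)$-module of highest weight $(j/2-\lambda'_w,\dots,j/2-\lambda'_1)$.
\end{fact}

Thus the $M_\lambda$ are the constituents of $\Lambda(K)^{\otimes w}$. The highest weights of the $M'_\lambda$ are all the dominant weights whose entries lie in $j/2+\bZ$ and have absolute value at most $j/2$. Put $M=\bigoplus M_\lambda$, $M'=\bigoplus M'_\lambda$, and
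\begin{align*}
A_{j,w}&=\big(\End(M)\otimes\cO(\Hom(K,V))\big)^{\Or(K)},\\
B_{j,w}&=\big(\End(M')\otimes\cO(\Hom(V,H))\big)^{\Spin(H)}.
\end{align*}
The quadratic forms on $K$ and $H$ give maps $\Hom(K,V)\to W$ and $\Hom(V,H)\to W^*$. By classical invariant theory $A_{j,w}$ is a finite $\cO(W)$-algebra and $B_{j,w}$ is a finite $\cO(W^*)$-algebra. Both are $G$-equivariant. In both, the part of weight zero is spanned by the idempotents $e_\lambda$, $\lambda\in\Gamma(j,w)$.

Let $\cY_j=[\Hom(K,V)/(\Or(K)\times G)]$, and let $\cA_{j,w}\subset\Perf(\cY_j)$ be the subcategory generated by the vector bundles $M_\lambda$. It is linear over $[W/G]$ and equivalent to $\Perf_G(A_{j,w})$. Each $M_\lambda$ is self-dual, so $A_{j,w}$ is isomorphic to its opposite. We use left modules for $A_{j,w}$ and right modules for $B_{j,w}$.

\subsection{The algebras $\cC_j$ and the statements of theorems}\label{ssec-statements}
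For $0\le j<N$ put
\[
w_j=\lceil (N+1-j)/2\rceil,\qquad B_j=B_{j,w_j}.
\]
Let $\epsilon(\lambda)\in\{0,1\}$ be the parity of $|\lambda|$. The element $-1\in\SO(H)$ acts on $\Hom(M'_\mu,M'_\lambda)$ by $(-1)^{\epsilon(\lambda)-\epsilon(\mu)}$, and so $-1\in G$ acts on $e_\lambda B_je_\mu$ by this sign. We make $B_j$ into a $\tG$-equivariant algebra by giving $e_\lambda B_je_\mu$ the $\Theta$-degree $\epsilon(\lambda)-\epsilon(\mu)$. The \emph{higher Clifford algebras} of $q$ are the derived pullbacks
\[
\cC_j=\phi^*B_j.
\]
They are described geometrically in \S\ref{sec-systems}.

Fix $1\le r<N$. Define $m_j$ by \eqref{mult}; in particular $m_j=0$ for $j>r$.

\begin{thm}\label{thm-univ}
The category $D^b_G(\check Z)$ is generated by objects $\cT_1,\dots,\cT_n$ such that
\begin{enumerate}
\item $\HOM(\cT_a,\cT_b)=0$ for $a>b$;
\item $\HOM(\cT_a,\cT_a)\cong B_{j(a)}$ as $G$-equivariant $\cO(W^*)$-algebras, and each $j$ occurs $m_j$ times among the $j(a)$.
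\end{enumerate}
\end{thm}

\begin{thm}\label{thm-main}
For every $(S,\cV,\cL,q)$ there is an $S$-linear semiorthogonal decomposition
\[
\Perf(F_r)=\big\langle\Perf(S,\cC_{j(1)}),\dots,\Perf(S,\cC_{j(n)})\big\rangle .
\]
\end{thm}

\section{The dual family}\label{sec-dual}

We first define the Fourier transform. Let $\cO_0$ be the structure sheaf of $0\in W$, regarded as a commutative algebra in $\Perf([W/G])$. It is represented by the Koszul algebra $\cO(W)\otimes\Lambda(W^*)$, with the exterior generators in degree $-1$. For a category $\cD$ linear over $[W/G]$ we put
\[
\fF(\cD)=\{\cO_0\text{-modules in }\cD\}.
\]
We make $\fF(\cD)$ into a $G$-category by letting a $G$-module $E$ of weight $d$ act as $E[-d]\otimes-$. With this convention, an extension of degree $d$ and weight $d$ lies in degree $0$ of $\HOM$.

Write $c=N-r$. In this section we prove the following two statements.

\begin{prop}\label{prop-fourier}
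\begin{enumerate}
\item If $\cD=\langle\cD_1,\dots,\cD_n\rangle$ is a semiorthogonal decomposition linear over $[W/G]$, then $\fF(\cD)=\langle\fF(\cD_1),\dots,\fF(\cD_n)\rangle$.
\item There is an equivalence of $G$-categories $\fF(D^b_G(Z))\simeq D^b_G(\check Z)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop-sod}
The category $D^b_G(Z)$ has a semiorthogonal decomposition, linear over $[W/G]$, consisting of $\binom{c-1}{s}$ copies of $\cA_{r-s,c}$ for $0\le s\le\min(r,c-1)$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop-fourier}}
The projection functors and the filtration which they define are linear, so they lift to $\cO_0$-modules. By the bar resolution, the complex of morphisms between two $\cO_0$-modules $C,D$ is a limit of the complexes $\RHom_\cD(\cO_0^{\otimes k}\otimes C,D)$. These vanish if $C\in\cD_a$, $D\in\cD_b$ and $a>b$. This proves (1).

As $Z$ is smooth, $\fF(D^b_G(Z))$ is the category of equivariant dg modules with bounded coherent cohomology over the sheaf of dg algebras $\Sym(\Sym^2U^*)\otimes\Lambda(W^*)$ on $\Gr(r,V)$. Here $U$ is the tautological subbundle. Let $E$ be the kernel of $W^*\otimes\cO\to\Sym^2U^*$. Its total space is $\check Z$, and the inclusion of $\Lambda(E)$ into this dg algebra is a quasi-isomorphism.

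We now use Koszul duality between the exterior and symmetric algebras of a vector bundle \cite{BGG,MR}. The functor $\on{R}\!\mathcal Hom_{\Lambda(E)}(\cO,-)$ identifies our category with that of equivariant perfect modules over $\Sym(E^*[-2])$. The center of $G$ acts trivially on $\Gr(r,V)$ and with weight $2$ on $E^*$. Applying $[d]$ to the part of weight $d$ therefore turns these modules into modules over $\Sym(E^*)=\cO_{\check Z}$. It also turns the action of $G$-modules on $\fF(D^b_G(Z))$ into the usual one. This proves (2).\qed

\subsection{Proof of Proposition~\ref{prop-sod}}
Let now $U=\bC^r$, and consider the stack
\[
\cX=[\Hom(U,V)\times\Sym^2U\,/\,(\GL(U)\times G)].
\]
It maps to $[W/G]$ by $(x,p)\mapsto xpx^t$, and $[Z/G]$ is the open substack where $x$ is injective. For $-1\le s\le r$ let $\cX_s\subset\cX$ be the open substack where $p$ has corank at most $s$. Let $\cW_s\subset\Perf(\cX_s)$ be generated by the bundles $\Sigma^\lambda U^*$, $\lambda\in P(r,c)$. Thus $\cX_r=\cX$ and $\cW_{-1}=0$. The next lemma is known; compare \cite{WZ}.

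\begin{lemma}\label{lem-kapranov}
Restriction is an equivalence $\cW_r\simeq D^b_G(Z)$.
\end{lemma}
\begin{proof}
The bundles generate $D^b_G(Z)$ by Kapranov's resolution of the diagonal \cite{Ka}, since $Z$ is affine over $\Gr(r,V)$. Let $\lambda,\mu\in P(r,c)$. Every summand $\Sigma^\kappa U^*$ of $\Sigma^\lambda U\otimes\Sigma^\mu U^*\otimes\Sym(\Sym^2U^*)$ has $\kappa_r\ge-c$. By Bott's theorem it has no higher cohomology on $\Gr(r,V)$. So there are no higher extensions between our bundles on $Z$, and there are none on $\cX$. The homomorphisms agree because the complement of $[Z/G]$ in $\cX$ has codimension $c+1\ge2$.
\end{proof}

The set $P(s,c-1-s)$ has $\binom{c-1}{s}$ elements. So it suffices to show, for $0\le s\le r$, that
\begin{equation}\label{step}
\cW_s=\big\langle\text{one copy of $\cA_{r-s,c}$ for each }\mu\in P(s,c-1-s),\ \cW_{s-1}\big\rangle .
\end{equation}

Put $j=r-s$. Let $i:\cS\to\cX_s$ be the closed substack where $p$ has corank $s$. Fix such a $p$. Its image $K\subset U$ is a nondegenerate quadratic space of dimension $j$. Put $Q=U/K$. The stabilizer of $p$ is $R=(\Or(K)\times\GL(Q))\ltimes\Hom(Q,K)$, and
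\[
\cS=[\Hom(U,V)/(R\times G)].
\]
The normal bundle of $\cS$ is $\Sym^2Q$. Restricting $x$ to $K$ defines $\pi:\cS\to\cY_j\times B\!\GL(Q)$. A splitting $U=K\oplus Q$ gives a section $\sigma$ of $\pi$.

For a perfect complex $C$ on $\cS$ we write
\[
\sigma^*C=\bigoplus_\kappa C_\kappa\boxtimes\Sigma^\kappa Q^*,\qquad C_\kappa\in\Perf(\cY_j),
\]
where $\kappa$ runs over the dominant weights in $\bZ^s$. We call $\kappa$ a \emph{type} of $C$ if $C_\kappa\ne0$. For a complex on $\cX_s$ the same notation refers to its restriction to $\cS$. From $\Lambda(U^*)=\Lambda(K^*)\otimes\Lambda(Q^*)$ we see that
\begin{equation}\label{types}
\text{if $C\in\cW_s$, then its types lie in $P(s,c)$ and all $C_\kappa$ lie in $\cA_{j,c}$.}
\end{equation}

\begin{lemma}\label{lem-stratum}
Suppose that each nonzero type of $C\in\Perf(\cS)$ has a negative entry. Then $\sigma^*$ induces an isomorphism $\on{R\Gamma}(\cS,C)\cong\on{R\Gamma}(\cY_j,C_0)$.
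\end{lemma}
\begin{proof}
The complex $\pi_*\cO$ is computed by the Chevalley--Eilenberg complex
\[
\cO\otimes\Sym(Q\otimes V^*)\otimes\Lambda(Q\otimes K^*).
\]
This is a polynomial representation in $Q$, and its part of degree $0$ in $Q$ is $\cO$. It follows that the lemma holds for $C=\pi^*(D\boxtimes\Sigma^\kappa Q^*)$.

It also follows that $\pi^*$ is fully faithful on the complexes with a fixed value of $|\kappa|$, and that the images for different values are semiorthogonal. These images generate $\Perf(\cS)$, since every representation of $R$ is filtered by representations of $\Or(K)\times\GL(Q)$. So $C$ has a finite filtration whose graded pieces are pullbacks along $\pi$. Applying $\sigma^*$, we find that their sum is $\pi^*\sigma^*C$. The lemma follows.
\end{proof}

We will combine this with the following consequence of the Littlewood--Richardson rule. Let $\nu$ be a partition and $\mu$ a dominant weight. Then
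\begin{equation}\label{LR}
\begin{gathered}
\text{if $\Sigma^\kappa Q^*\subset\Sigma^\nu Q\otimes\Sigma^\mu Q^*$ and $\kappa$ has no negative entry,}\\
\text{then $\nu\subset\mu$ and $|\kappa|=|\mu|-|\nu|$.}
\end{gathered}
\end{equation}
Indeed, the inclusion means that $\Sigma^\mu Q^*\subset\Sigma^\kappa Q^*\otimes\Sigma^\nu Q^*$.

For $\mu\in P(s,c-1-s)$ define
\[
\Phi_\mu:\cA_{j,c}\to\Perf(\cX_s),\qquad\Phi_\mu(D)=i_*\pi^*(D\boxtimes\Sigma^\mu Q^*).
\]
This functor is linear over $[W/G]$, because on $\cS$ the tensor $xpx^t$ depends only on $x|_K$.

\begin{lemma}\label{lem-bott}
The image of $\Phi_\mu$ lies in $\cW_s$.
\end{lemma}
\begin{proof}
As $\Or(K)$-modules, $\Lambda(K)\otimes\det K\cong\Lambda(K)$. So each $M_\lambda$ with $\lambda\in\Gamma(j,c)$ is a summand of $D=\Sigma^\alpha K^*\otimes(\det K)^s$ for some $\alpha\in P(j,c)$. It is enough to treat these $D$.

Let $f:\widetilde\cX\to\cX$ be the stack of triples $(x,p,K)$ with $K\in\Gr(j,U)$ and $p\in\Sym^2K$. Over $\cX_s$ the map $f$ is an isomorphism onto $\cS$. Hence $\Phi_\mu(D)$ is the restriction of
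\[
f_*\big(\Sigma^\alpha K^*\otimes(\det K)^s\otimes\Sigma^\mu Q^*\big),
\]
where $K$ and $Q$ now denote the tautological bundles.

In the Grassmannian bundle over $\cX$, the stack $\widetilde\cX$ is the zero locus of a regular section of $\Sym^2U/\Sym^2K$. The Koszul resolution is filtered by summands of $\Lambda(K^*\otimes Q^*)\otimes\Lambda(\Sym^2Q^*)$. The first factor contributes at most $s$ columns for $K^*$ and $j$ columns for $Q^*$. The second contributes at most $s+1$ columns for $Q^*$. So our complex is built from direct images of bundles $\Sigma^\beta K^*\otimes\Sigma^\gamma Q^*$ with
\[
-s\le\beta_k\le c,\qquad 0\le\gamma_k\le(c-1-s)+j+(s+1)=c+j.
\]
All entries of $(\beta,\gamma)+(r-1,\dots,1,0)$ then lie between $0$ and $c+r-1$. By Bott's theorem, each direct image is zero or a shift of $\Sigma^\lambda U^*$ with $\lambda\in P(r,c)$.
\end{proof}

\begin{proof}[Proof of \eqref{step}]
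Suppose that $C\in\cW_s$ has no type strictly contained in $\mu$. By \eqref{LR}, Lemma~\ref{lem-stratum} applies to $i^*C^\vee\otimes\pi^*(D\boxtimes\Sigma^\mu Q^*)$. It gives
\begin{equation}\label{adj}
\RHom(C,\Phi_\mu D)=\RHom(C_\mu,D).
\end{equation}
The functor $i^*i_*$ has a filtration with graded pieces $-\otimes\Lambda^k(\Sym^2Q^*)[k]$. So every type of $\Phi_\nu D$ contains $\nu$, and $(\Phi_\nu D)_\nu=D$. Now \eqref{adj} shows that $\Phi_\mu$ is fully faithful, and that $\RHom(\Phi_\nu D',\Phi_\mu D)=0$ unless $\nu\subset\mu$.

Let $\cW_s^\circ\subset\cW_s$ consist of the objects with no type in $P(s,c-1-s)$. This set of partitions is closed under taking subpartitions. So \eqref{adj} shows that there are no morphisms from $\cW_s^\circ$ to the images of the $\Phi_\mu$.

Suppose that $C\in\cW_s$ has a type $\mu\in P(s,c-1-s)$, and take $|\mu|$ minimal. By \eqref{types} and \eqref{adj}, the identity of $C_\mu$ gives a morphism $C\to\Phi_\mu(C_\mu)$. Its cone lies in $\cW_s$ by Lemma~\ref{lem-bott}. The cone does not have the type $\mu$, and any new type strictly contains $\mu$. After finitely many such steps we reach $\cW_s^\circ$. Thus the images of the $\Phi_\mu$ and the category $\cW_s^\circ$ form a semiorthogonal decomposition of $\cW_s$.

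It remains to show that restriction is an equivalence $\cW_s^\circ\to\cW_{s-1}$. Both sides vanish for $s=0$, so let $s\ge1$ and $C,C'\in\cW_s^\circ$. The cohomology of $C^\vee\otimes C'$ with supports in $\cS$ has an exhaustive filtration. Its graded pieces are shifts of
\[
\on{R\Gamma}\big(\cS,\ i^*C^\vee\otimes i^*C'\otimes(\det Q)^{s+1}\otimes\Sym^k(\Sym^2Q)\big),\qquad k\ge0.
\]
By \eqref{types}, every type of the product of the last three factors has first entry at most $c-s-1$. Every type of $C$ is a partition with first entry at least $c-s$. By \eqref{LR}, all types of the whole product have a negative entry. So the graded pieces vanish by Lemma~\ref{lem-stratum}, and restriction is fully faithful on $\cW_s^\circ$.

The objects $\Phi_\mu D$ restrict to zero, so the image of $\cW_s^\circ$ contains the generators of $\cW_{s-1}$. As $\cW_s^\circ$ is idempotent complete, the image is all of $\cW_{s-1}$.
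\end{proof}

The proof of Proposition~\ref{prop-sod} is complete.

\section{Proof of the main theorems}\label{sec-proof}

We use the following result of \S\ref{sec-ext} (Theorem~\ref{thm-dual}). If $j+2w>N$, then $A_{j,w}$ has finite global dimension, and there is an equivalence of $G$-categories
\begin{equation}\label{dual}
\fF(\cA_{j,w})\simeq\Perf_G(B_{j,w})
\end{equation}
which sends the simple module $\bC e_\lambda$ to the projective module $e_\lambda B_{j,w}$.

\subsection{Proof of Theorem~\ref{thm-univ}}
For $s\le c-1$ we have $(r-s)+2c=N+c-s>N$. So Propositions~\ref{prop-fourier} and~\ref{prop-sod} give a decomposition of $G$-categories
\begin{equation}\label{coarse}
D^b_G(\check Z)=\Big\langle\tbinom{c-1}{s}\text{ copies of }\Perf_G(B_{r-s,c}),\ \ 0\le s\le\min(r,c-1)\Big\rangle.
\end{equation}
We refine it by the following lemma.

\begin{lemma}\label{lem-pascal}
Let $j<N$ and $j+2w\ge N+3$. There is a decomposition of $G$-categories
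\[
\Perf_G(B_{j,w})=\big\langle\Perf_G(B_{j-2,w}),\ \Perf_G(B_{j,w-1})\big\rangle,
\]
where the first component is omitted if $j\le1$.
\end{lemma}
\begin{proof}
Note that $w\ge2$. Let $e\in A_{j,w}$ be the sum of the $e_\lambda$ with $\lambda_1<w$. Then $eA_{j,w}e=A_{j,w-1}$, and this algebra has finite global dimension. So $C\mapsto eC$ preserves perfect complexes, and it is right adjoint to the inclusion $\cA_{j,w-1}\subset\cA_{j,w}$. We obtain $\cA_{j,w}=\langle\cN,\cA_{j,w-1}\rangle$, where $\cN$ consists of the complexes with $eC=0$. Apply $\fF$. By \eqref{dual} it remains to identify $\fF(\cN)$.

The cohomology of an object of $\fF(\cN)$ is finite-dimensional and killed by $e$. So $\fF(\cN)$ is generated by the simple modules $\bC e_\lambda$ with $\lambda_1=w$. By Fact~\ref{howe}, these are the $\lambda$ for which the highest weight of $M'_\lambda$ has first entry at most $j/2-1$. There are none if $j\le1$. Otherwise these $M'_\lambda$ are exactly the modules used to define $B_{j-2,w}$. Hence the sum of the corresponding projective modules $e_\lambda B_{j,w}$ has endomorphism algebra $B_{j-2,w}$.
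\end{proof}

Put $h=\lfloor(j+2w-N-1)/2\rfloor$. Then $h=0$ if and only if $w=w_j$, and $h$ drops by one in both components of the lemma. So $\Perf_G(B_{j,w})$ decomposes into $\binom hk$ copies of $\Perf_G(B_{j-2k})$ for $0\le 2k\le j$. For $(j,w)=(r-s,c)$ we have $h=\lfloor(c-1-s)/2\rfloor$. Comparing with \eqref{mult}, we see that \eqref{coarse} refines to a decomposition with $m_j$ copies of $\Perf_G(B_j)$. Let $\cT_a$ be the image of the free module $B_{j(a)}$ in the $a$-th component.

So far $\HOM(\cT_a,\cT_a)\cong B_j$, $j=j(a)$, is only an isomorphism of $G$-algebras. The $\cO(W^*)$-algebra structure of the left side is given by a $G$-equivariant linear map from $W$ to the center of $B_j$. This center is $\cO(\Hom(V,H))^{\SO(H)}$. Indeed, this is clear for $j=0$. For $j\ge1$ we have $\dim H\le N+1$, so $\SO(H)$ acts freely over a dense open subset of the quotient. Thus $B_j$ is a torsion-free, generically Azumaya algebra over this normal ring of invariants.

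The part of weight $2$ of the center contains $W$ exactly once. So the two maps $W\to B_j$ differ by a scalar. The scalar is nonzero: $B_j$ is infinite-dimensional, while $\HOM(\cT_a,\cT_a)$ is finite over $\cO(W^*)$ because $\check Z\to W^*$ is proper. Composing the isomorphism with a central element of $G$, we make the scalar equal to $1$.\qed

\subsection{Proof of Theorem~\ref{thm-main}}
We first extend the equivariant structure to $\tG$. The idempotents $e_\lambda$ split $\cT_a$ into summands $\cT_{a,\lambda}$ whose equivariant endomorphisms are scalars. As $-1\in G$ acts trivially on $\check Z$, it acts on each $\cT_{a,\lambda}$ by a sign. The product of the signs for $\lambda$ and $\mu$ is its action on $e_\lambda B_je_\mu$, and this space is nonzero since $B_j$ is generically Azumaya. So the sign is $(-1)^{\epsilon(\lambda)+n_a}$ for some integer $n_a$. Give $\cT_{a,\lambda}$ the $\Theta$-degree $\epsilon(\lambda)+n_a$. Then $\cT_a$ and the isomorphism in Theorem~\ref{thm-univ}(2) become $\tG$-equivariant.

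Let $\cT_a^S\in\Perf(F_r)$ be the pullback of $\cT_a$, and let $\varpi:F_r\to S$ be the projection. By derived base change,
\[
\varpi_*\on{R}\!\mathcal Hom(\cT_a^S,\cT_a^S)\cong\cC_{j(a)},\qquad\varpi_*\on{R}\!\mathcal Hom(\cT_a^S,\cT_b^S)=0\quad(a>b).
\]
Hence the functors $-\otimes_{\cC_{j(a)}}\cT_a^S$ are $S$-linear embeddings of $\Perf(S,\cC_{j(a)})$ with semiorthogonal images.

To see that the images generate, we must show that a quasi-coherent complex $C$ vanishes if $\varpi_*\on{R}\!\mathcal Hom(\cT_a^S,C)=0$ for all $a$. This is local on $S$. So assume that $S$ is affine and that $\cV$ and $\cL$ are trivial. Then we have an affine morphism $F_r\to\check Z$, and the direct image of $C$ on $\check Z$ is right orthogonal to all $\cT_a$. By Theorem~\ref{thm-univ} it is right orthogonal to the bundles $\Sigma^\lambda U^*$, which generate $D^b(\check Z)$. So it vanishes, and $C=0$.\qed

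\section{Extensions between simple modules}\label{sec-ext}

In this section we compute the Fourier transform of $\cA_{j,w}$. Write $A=A_{j,w}$, $B=B_{j,w}$, and $A^0=\bigoplus\bC e_\lambda$ for the sum of the simple $A$-modules of weight zero. Let
\[
\hat A=A\otimes_{\cO(W)}^{\on L}\cO_0=A\otimes\Lambda(W^*).
\]

\begin{thm}\label{thm-dual}
Assume that $j+2w>N$. Then $A$ and $B$ have finite global dimension. There is an equivalence of $G$-categories $\fF(\cA_{j,w})\simeq\Perf_G(B)$ which sends $\bC e_\lambda$ to $e_\lambda B$.
\end{thm}

We prove this by writing down an injective resolution of $A^0$ over $\hat A$.

\subsection{The complex $\bL$}
Choose a basis of $V$ and orthonormal bases of $K$ and $H$. Let
\[
\cP=\Sym(V\otimes(K\oplus H))=\bC[x_{ia},y_{ib}],\qquad i\le N,\ \ a\le j,\ \ b\le2w.
\]
The ring $\cO(\Hom(V,H))=\bC[y]$ acts on $\cP$ by multiplication. The ring $\cO(\Hom(K,V))$ acts by the operators $\partial/\partial x_{ia}$.

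Let $u=(u_{ik})$ run over an orthonormal basis of the real symmetric matrices, viewed as a basis of $W$. Let $\varepsilon_u$ and $\iota_u$ be the exterior multiplications and the dual contractions on $\Lambda(W)$, and let $\tau$ be the parity operator of $\Lambda(W)$. Put
\[
R^x_u=\sum_{i,k,a}u_{ik}x_{ia}x_{ka},\qquad
\Delta^x_u=\sum_{i,k,a}u_{ik}\frac{\partial^2}{\partial x_{ia}\partial x_{ka}},\qquad
E_{ab}=\sum_iy_{ib}\frac{\partial}{\partial x_{ia}},
\]
and define $R^y_u$ and $\Delta^y_u$ in the same way. The operators $E_{ab}$, $R^y_u$, $\Delta^x_u$ commute with each other, and
\begin{equation}\label{square}
\sum_{a,b}E_{ab}^2=\sum_uR^y_u\Delta^x_u.
\end{equation}
Let $c_{ab}$ be the Clifford generators of $K\otimes H$ acting on $\bS^*$. They anticommute, and we normalize them by $c_{ab}^2=-1$. On $\bS^*\otimes\cP\otimes\Lambda(W)$ define
\[
d=\tau\sum_{a,b}c_{ab}E_{ab}+\sum_u\big(\iota_uR^y_u+\varepsilon_u\Delta^x_u\big).
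\]
The two terms anticommute, so \eqref{square} gives $d^2=0$. The operator $d$ commutes with $G\times\Or(K)\times\Spin(H)$. It has degree $1$ if we define the cohomological degree to be the degree in $y$ plus the exterior degree. We put
\[
\bL=\big(M\otimes M'\otimes\bS^*\otimes\cP\otimes\Lambda(W)\big)^{\Or(K)\times\Spin(H)}.
\]
The algebras $A$ and $B$ act on $\bL$, and they commute with each other, with $d$ and with the $\iota_u$. Since $d\iota_u+\iota_ud=\Delta^x_u$, the contractions make $\bL$ a dg module over $\hat A$. By Fact~\ref{howe}, the part of weight zero of $\bL$ is the submodule $A^0$.

\begin{prop}\label{prop-acyclic}
If $j+2w>N$, the inclusion $A^0\to\bL$ is a quasi-isomorphism.
\end{prop}

\subsection{Proof of Proposition~\ref{prop-acyclic}}
Give $\cP$ the Hermitian form for which each variable is adjoint to the corresponding derivative. Give $\Lambda(W)$ the form for which $\varepsilon_u^*=\iota_u$, and $\bS^*$ a form for which $c_{ab}^*=-c_{ab}$. The weight spaces are finite-dimensional, so the cohomology of $d$ is the kernel of $d+d^*$. Regrouping the terms, we find
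\[
d+d^*=\tau D+(\delta+\delta^*),\qquad
D=\sum_{a,b}c_{ab}(E_{ab}-E_{ab}^*),\qquad
\delta=\sum_u\iota_u(R^x_u+R^y_u).
\]

The operators $E_{ab}-E_{ab}^*$ are the elementary rotations in $\mathfrak g=\so(K\oplus H)$ which mix $K$ and $H$. So $D$ is the Dirac operator of the $\mathfrak g$-module $\cP$ for the symmetric pair $(\mathfrak g,\mathfrak k)$, where $\mathfrak k=\so(K)\oplus\so(H)$. The operators $R^x_u+R^y_u$ and $\Delta^x_u+\Delta^y_u$ commute with $\mathfrak g$. Hence the self-adjoint operators $\tau D$ and $\delta+\delta^*$ anticommute, and
\begin{equation}\label{kernel}
\ker(d+d^*)=\ker D\cap\ker(\delta+\delta^*).
\end{equation}

As $\dim H$ is even, $\mathfrak g$ and $\mathfrak k$ have the same rank. We use the following fact, where $\rho_{\mathfrak g}$ and $\rho_{\mathfrak k}$ are the half-sums of positive roots.

\begin{fact}[\cite{Pa,Ko}]
Let $L_\xi$ be the finite-dimensional irreducible $\mathfrak g$-module of highest weight $\xi$. If the $\mathfrak k$-module of highest weight $\kappa$ occurs in the kernel of $D$ on $\bS^*\otimes L_\xi$, then $\kappa+\rho_{\mathfrak k}$ is conjugate to $\xi+\rho_{\mathfrak g}$ under the Weyl group of $\mathfrak g$.
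\end{fact}

Only the $\mathfrak k$-types of $(M\otimes M')^*$ contribute to $\bL$. The weights of $M$ have entries of absolute value at most $w$, and those of $M'$ have entries of absolute value at most $j/2$. So for these types every entry of $\kappa+\rho_{\mathfrak k}$ has absolute value at most $w+j/2-1$. This number is the first entry of $\rho_{\mathfrak g}$. It follows that $\xi=0$.

On the $\mathfrak g$-invariants of $\cP$ the operator $D$ vanishes. So by \eqref{kernel} the cohomology of $\bL$ is
\[
(M\otimes M'\otimes\bS^*)^{\Or(K)\times\Spin(H)}\otimes H^*\big(\cP^{\SO(K\oplus H)}\otimes\Lambda(W),\,\delta\big).
\]
The first factor is $A^0$. Since $\dim(K\oplus H)>N$, the fundamental theorems of invariant theory show that $\cP^{\SO(K\oplus H)}$ is the polynomial ring on the elements $R^x_u+R^y_u$. The operator $\delta$ is its Koszul differential, so the second factor is $\bC$.\qed

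\subsection{Proof of Theorem~\ref{thm-dual}}
Let $I_\lambda$ be the graded dual of $e_\lambda\hat A$. It is a homotopy injective graded module over $\hat A$, and also over $A$. Forgetting the differential, Fact~\ref{howe} gives
\[
\bL=\bigoplus_\lambda\,(M\otimes M_\lambda^*\otimes\bC[x])^{\Or(K)}\otimes\Lambda(W)\otimes Be_\lambda=\bigoplus_\lambda I_\lambda\otimes Be_\lambda .
\]
The degree in $y$ defines a decreasing filtration of $\bL$ by dg submodules. It is finite in each weight and split over the underlying graded algebra. Its graded pieces are finite sums of shifts of the $I_\lambda$. So $\bL$ is homotopy injective over $\hat A$ and over $A$, and by Proposition~\ref{prop-acyclic} it is a resolution of $A^0$.

Over $A$ we obtain $\RHom_A(A^0,A^0)=B\otimes\Lambda(W)$, with differential $\sum\iota_uR^y_u$. This is the Koszul complex of the finite $\cO(W^*)$-module $B$, so its cohomology is finite-dimensional. Hence $A$ has finite global dimension.

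It follows that $\fF(\cA_{j,w})$ is the category of equivariant dg $\hat A$-modules whose total cohomology is finitely generated over $A$. Such cohomology is killed by $W^*$, so it is finite-dimensional. As $\hat A$ lies in nonpositive degrees, truncation shows that $A^0$ generates $\fF(\cA_{j,w})$.

Over $\hat A$ we obtain $\RHom_{\hat A}(A^0,\bL)=B$ with zero differential, where the part of weight $k$ lies in degree $k$. The action of $B$ on $\bL$ gives a map of algebras $B\to\RHom_{\hat A}(\bL,\bL)$. Its composite with the restriction to $A^0$ is the identity, so it is a quasi-isomorphism. (Sign conventions may change the product of elements of weights $k$ and $l$ by $(-1)^{kl}$. This is undone by multiplying the part of weight $k$ by $(-1)^{k(k-1)/2}$.)

Thus in the $G$-category $\fF(\cA_{j,w})$ we have $\HOM(A^0,A^0)=B$ in degree $0$, and $\HOM(A^0,-)$ is the required equivalence. Finally, $I_\lambda$ has finite-dimensional cohomology and is sent to the simple $B$-module $\bC e_\lambda$. So the simple graded $B$-modules are perfect, and $B$ has finite global dimension.\qed

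\section{Linear systems of quadrics}\label{sec-systems}

In this section we describe the algebras $\cC_j$ geometrically and apply Theorem~\ref{thm-main}.

\subsection{Double covers of degeneracy loci}
Let $S_\rho\subset S$ be the locus where $q$ has rank at most $\rho$. For even $\rho$ with $2\le\rho\le N$, let $T_\rho\to S$ be the pullback along $\phi$ of the affine quotient of $\Hom(V,\bC^\rho)$ by $\SO(\rho)$, on which $\Theta$ acts trivially. This is the double cover of $S_\rho$ studied in \cite{HT,DK}. For $\rho=N$ it is the discriminant cover.

We call $q$ \emph{transversal} if $\phi$ is smooth. This means that $S$ is smooth and that $q$ is transverse to the rank strata. In this case $F_r$ is smooth of the expected dimension.

\begin{prop}\label{prop-geom}
\begin{enumerate}
\item We have $\cC_0=\cO_S$. If $q$ vanishes nowhere, then $\cC_1$ is Morita equivalent to $\Cl_0$.
\item If $q$ is transversal, then every $\cC_j$ is a sheaf of algebras of finite homological dimension.
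\item Let $q$ be transversal and $\rho=2w_j\le N$. Then $\cC_j$ is a sheaf of algebras on $T_\rho$. Over the complement of $S_{\rho-2}$, the variety $T_\rho$ is smooth and $\cC_j$ is an Azumaya algebra, which is split if $j$ is even.
\end{enumerate}
\end{prop}
\begin{proof}
As $2w_0>N$, we have $B_0=\cO(W^*)$. For $j=1$ we have $\End(M')=\Cl(H)$ and $\dim H\ge N$. The universal Clifford algebra of $V$ over $\cO(W^*)$ maps onto the $\Or(H)$-invariants of $\Cl(H)\otimes\cO(\Hom(V,H))$, by the first fundamental theorem. This map is injective, as one sees at a general point of $\Hom(V,H)$. The volume element of $\Cl(H)$ is invertible and transforms by $\det$, so adjoining it gives all the $\SO(H)$-invariants. Hence, locally on $S$,
\[
\cC_1=\begin{pmatrix}\Cl_0&\Cl_1\\ \Cl_1&\Cl_0\end{pmatrix},
\]
where $\Cl_1$ is the odd part of the Clifford algebra. The diagonal entries glue to $\Cl_0$ globally. If $q$ vanishes nowhere, then $\Cl_1\cdot\Cl_1=\Cl_0$. This proves (1). Part (2) follows from Theorem~\ref{thm-dual} and the smoothness of $\phi$.

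For (3), consider the maps $V\to H$ which induce a form of rank at least $\rho-1$. The image of such a map contains a nondegenerate hyperplane of $H$, so its stabilizer in $\SO(H)$ is trivial. By Luna's theorem these maps form a principal $\SO(H)$-bundle over an open subset of the quotient, which is therefore smooth. Over it $B_j$ is the associated bundle with fiber $\End(M')$, so it is Azumaya.

If $j$ is even, $M'$ is a representation of $\SO(H)$ and descends to a $G$-equivariant vector bundle. The element $-1\in G$ acts on its summands by $(-1)^{\epsilon(\lambda)}$, up to a common sign. So the bundle is $\tG$-equivariant, compatibly with the structure on $B_j$, and its pullback splits $\cC_j$.
\end{proof}

\begin{corollary}\label{cor-geom}
Let $q$ be transversal.
\begin{enumerate}
\item Let $N$ be even, and suppose that $q$ has corank at most $1$ everywhere. Then $D^b(F_r)$ decomposes into $m_0$ copies of $D^b(S)$, $m_1$ copies of $D^b(S,\Cl_0)$, and $m_2$ copies of $D^b(T_N)$.
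\item Let $N$ be odd, and suppose that $q$ has corank at most $2$ everywhere. Then $D^b(F_r)$ decomposes into $m_0$ copies of $D^b(S)$, $m_1$ copies of $D^b(S,\Cl_0)$, $m_2$ copies of $D^b(T_{N-1})$, and $m_3$ copies of $D^b(T_{N-1},\alpha)$ for a Brauer class $\alpha$.
\end{enumerate}
\end{corollary}
\begin{proof}
For even $N$ we have $2w_2=N$, and $2w_j\le N-2$ for $j\ge3$. For odd $N$ we have $2w_2=2w_3=N-1$, and $2w_j\le N-3$ for $j\ge4$. Apply Theorem~\ref{thm-main} and Proposition~\ref{prop-geom}.
\end{proof}

For general linear systems of quadrics, (1) covers pencils and nets, and (2) covers systems of dimension at most $5$.

\subsection{Pencils}

\begin{corollary}\label{cor-pencil}
Let $S=\bP^1$ be a pencil of quadrics in $\bP^{N-1}$ whose base locus is a smooth complete intersection, and let $1\le r<N$.
\begin{enumerate}
\item If $N=2g+2$, then $D^b(F_r)$ decomposes into $2m_0$ exceptional objects and $m_1+m_2$ copies of $D^b(C)$, where $C$ is the associated hyperelliptic curve of genus $g$.
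\item If $N=2g+1$, then $D^b(F_r)$ decomposes into $2m_0+2N(m_2+m_3)$ exceptional objects and $m_1$ copies of the derived category of the square root stack of $\bP^1$ along the discriminant.
\end{enumerate}
\end{corollary}
\begin{proof}
The discriminant consists of $N$ distinct points, so $q$ is transversal and has corank at most $1$. By \cite{Ku1} and Tsen's theorem, $D^b(\bP^1,\Cl_0)$ is the derived category of $C$ in the first case and of the root stack in the second. In the first case $T_N=C$. In the second, $T_{N-1}$ consists of $2N$ reduced points. Now use Corollary~\ref{cor-geom}.
\end{proof}

\begin{example}[Lines and planes]
For $r=2$ formula \eqref{mult} gives
\[
m_2=1,\qquad m_1=N-3,\qquad m_0=\binom{N-3}{2}+\Big\lfloor\frac{N-3}{2}\Big\rfloor .
\]
For a pencil in $\bP^{2g+1}$ we obtain $2g$ copies of $D^b(C)$ and $4g(g-1)$ exceptional objects.

For $r=3$ and $N=8$ we have $(m_0,m_1,m_2,m_3)=(8,8,4,1)$. So the scheme of planes in a pencil of quadrics in $\bP^7$ has a decomposition into $16$ exceptional objects and $12$ copies of $D^b(C)$, with $C$ of genus $3$. This gives the Euler characteristic $16-48=-32$. The smooth fibers have Euler characteristic $32$ and the eight singular ones have Euler characteristic $20$, so a direct count also gives $2\cdot32-8\cdot12=-32$.
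\end{example}

\end{document}
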